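\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Galois groups, rigid graphs and block structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a graph which is minimally rigid in the plane. With generic edge
lengths it has finitely many complex realisations, and these are permuted by a
Galois group. We show that the realisations form a \emph{poset block
structure}, and we determine the Galois group for every such $G$. It is an
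explicit subgroup of a \emph{generalised wreath product} of symmetric groups
and Weyl groups of type $D$.

As a consequence we characterise the rigid graphs whose realisations can be
found by radicals. This proves the conjecture of Owen and Power that no
$3$-connected minimally rigid graph is solvable by radicals, and the conjecture
of Jackson and Owen that a $3$-connected graph is solvable by radicals if and
only if it is redundantly rigid. Both were known for planar graphs. We also
show that a minimally rigid graph on $n\ge3$ vertices has at least $2^{n-3}$
non-congruent complex realisations.
\end{abstract}

\section{Introduction}

Let $G$ be a graph whose vertices are placed at generic points of the plane,
and suppose that we are told only the lengths of the edges. If $G$ is rigid,
then the positions of the vertices are, up to isometry, algebraic functions of
these lengths. We ask which permutation group is attached to these functions,
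and when they can be expressed by radicals.

If $G$ is built by repeatedly pinning three rigid pieces together in a triangle,
then square roots suffice. A conjecture going back to Owen~\cite{owen} says
that no other minimally rigid graph can be solved by radicals of any degree.
Owen and Power~\cite{op} stated it for $3$-connected graphs and proved the
planar case. Jackson and Owen~\cite{jo-rad} extended both the conjecture and
the planar theorem to graphs with redundant edges. Makhul, Schicho and
Warren~\cite{msw} found the Galois group for graphs built by adding vertices of
degree two.

Our starting point is a theorem of Anagnostopoulou-Merkouri, Bailey and
Cameron~\cite{abc}. They show that a transitive group preserving a distributive
lattice of commuting partitions embeds in a generalised wreath product, with one
factor for each element of the underlying poset. We find such a lattice on the
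realisations of a minimally rigid graph. The poset consists of certain rigid
subgraphs, which we call \emph{primes}. This leaves two tasks: to identify the
factor at each prime, and to identify the image of the embedding.

Section~\ref{s:rigid} sets up the primes and the block structure, and
Section~\ref{s:hist} discusses earlier work. The main results are in
Section~\ref{s:galois}. In outline, they are as follows.
\begin{enumerate}
\item A minimally rigid graph on $n$ vertices has at least $2^{n-2}$ complex
realisations up to direct isometries (Theorem~\ref{t:count}).
\item Each factor of the Galois group is $S_2$, or $S_d$ with $d\ge6$, or
$W(D_c)$ with $c\ge8$. The group consists of those elements of the generalised
wreath product whose component functions are invariant under partial
reflections (Theorem~\ref{t:main}).
\item For every rigid graph, solvability by radicals and by square roots are
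equivalent, and can be read off from the primes (Theorem~\ref{t:rad}). The
conjectures of Owen--Power and Jackson--Owen follow (Corollary~\ref{c:conj}).
\end{enumerate}
Section~\ref{s:misc} contains examples and questions.

\section{Rigid Graphs}\label{s:rigid}

\subsection{Realisations}

Let $G=(V,E)$ be a simple graph on $n$ vertices, and let $i(X)$ be the number of
edges inside $X\subseteq V$. The graph is \emph{sparse} if $i(X)\le2|X|-3$
whenever $|X|\ge2$. It is \emph{Laman}, or minimally rigid, if also $|E|=2n-3$.
It is \emph{rigid} if it has a spanning Laman subgraph, and \emph{redundantly
rigid} if it stays rigid when any one edge is deleted. Rigid graphs with
$n\ge3$ are $2$-connected.

A \emph{configuration} is a map $p:V\to\C^2$, where $\C^2$ has the standard
bilinear form. For $e=uv$ put $p_e=p_u-p_v$ and
$\lambda_e(p)=\langle p_e,p_e\rangle$. We use ``length'' and ``distance'' for
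these squared quantities, and call $p$ and $q$ \emph{equivalent} if they have
the same edge lengths. By Laman's theorem~\cite{laman}, the functions
$\lambda_e$ are algebraically independent if and only if $G$ is sparse.

We often use isotropic coordinates $(x,y)$, in which the quadratic form is
$xy$. The \emph{direct} isometries are then $(x,y)\mapsto(tx+a,t^{-1}y+b)$, and
exchanging $x$ and $y$ gives the mirror image $\bar p$. Two configurations
having the same distances between all pairs, not all zero, are congruent.

Let $G$ be Laman. The configurations with non-zero edge lengths, modulo direct
isometries, form a variety $\cX(G)$. Normalising one edge identifies it with an
open subset of $\C^{2n-3}$, and $\lambda:\cX(G)\to\C^E$ is generically finite.
A point of an irreducible variety over $\overline\Q$ is \emph{generic} if it
lies in no proper subvariety defined over $\overline\Q$. We replace
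configurations by generic directly congruent copies without comment. Thus a
configuration of $G$ is generic exactly when its edge lengths are algebraically
independent.

Let $\Omega(G)$ be the fibre of $\lambda$ over a generic point. Its elements are
the \emph{realisations}. The monodromy group $\Gamma(G)$ is transitive on
$\Omega(G)$ and commutes with $p\mapsto\bar p$. It equals the Galois group over
$\C(\lambda_e:e\in E)$; see~\cite{harris}.

For any graph, a \emph{motion} at $p$ is a map $w:V\to\C^2$ with
$\langle p_e,w_e\rangle=0$ for all edges $e$. It is \emph{trivial} if it comes
from an infinitesimal isometry of the plane. A \emph{stress} is a vector
$\omega\in\C^E$ annihilating the image of $d\lambda$, so that
$\sum_u\omega_{uv}(p_u-p_v)=0$ at every vertex $v$. We call $p$ \emph{critical}
if it has a non-zero stress. For $G$ Laman and $p\in\cX(G)$, this is equivalent
to having a non-trivial motion.

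The sparse edge sets are the independent sets of a matroid. A graph with
$n\ge3$ and no isolated vertices is \emph{$M$-connected} if this matroid is
connected on its edge set. A \emph{$1$-extension} deletes an edge $ab$ and adds
a vertex joined to $a$, $b$ and one other vertex. We need the following results
of Jackson and Jord\'an~\cite{jj}.

\begin{theorem}\label{t:jj}
\begin{enumerate}
\item An $M$-connected graph is redundantly rigid. For $3$-connected graphs the
converse holds.
\item A $3$-connected $M$-connected graph can be built from $K_4$ by edge
additions and $1$-extensions, through graphs with the same two properties.
\item Let $C$ be $M$-connected, and the union of induced subgraphs on $V_1$ and
$V_2$, where $V_1\cap V_2=\{a,b\}$ and $|V_i|\ge3$. Then both graphs
$C[V_i]+ab$ are $M$-connected.
\end{enumerate}
\end{theorem}

\subsection{Tight sets and primes}

In a sparse graph, a set $X$ with $|X|\ge2$ is \emph{tight} if $i(X)=2|X|-3$.
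We identify it with the Laman graph that it induces. Two sets \emph{overlap} if
they share at least two vertices. The next lemma is standard.

\begin{lemma}\label{l:tight}
Let $G$ be sparse.
\begin{enumerate}
\item If tight sets $X$ and $Y$ overlap, then $X\cap Y$ and $X\cup Y$ are tight,
and each edge of $X\cup Y$ lies in $X$ or $Y$.
\item If $a,b,c$ are distinct, and three tight sets contain $\{a,b\}$, $\{b,c\}$
and $\{a,c\}$ respectively, then their union is tight and has no further edges.
\item If $v$ has degree $3$, then $G-v+ab$ is sparse for some non-adjacent
neighbours $a,b$ of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), equality must hold in $i(X)+i(Y)\le i(X\cap Y)+i(X\cup Y)$. Part (b)
follows from (a) if two of the sets overlap, and by counting otherwise. If (c)
failed, (b) would give a tight set of $G-v$ containing all three neighbours.
Adding $v$ to it would violate sparsity.
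\end{proof}

From now on $G$ is Laman unless we say otherwise. Any two vertices lie in a
least tight set $[u,v]$. If $uv\notin E$, then $[u,v]+uv$ is a circuit of the
matroid, and so is $M$-connected.

\paragraph{Definition} A tight set $H$ with $|H|\ge3$ is a \emph{prime} if no
two of its maximal proper tight subsets overlap. These subsets $B_1,\dots,B_k$
are the \emph{bodies} of $H$; they partition its edges. A vertex lying in two or
more bodies is a \emph{joint}. We write $J$ for the set of joints, and
$J_i=J\cap B_i$.

\medskip

Call two vertices \emph{inseparable} if no set of at most two other vertices
separates them.

\begin{lemma}\label{l:prime}
Let $H$ be a prime, and let $m_u$ be the number of bodies containing $u$.
\begin{enumerate}
\item We have $\sum_u(m_u-1)=3(k-1)/2$ and $\sum_i(2|J_i|-3)=2|J|-3$. The number
$k$ is odd and at least $3$, and $|J_i|\ge2$ for all $i$.
\item If $k=3$, there are three joints, and the $J_i$ are their three pairs. If
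$k\ge5$, then $|J|\ge4$, the minimum degree is $3$, and three vertices which lie
pairwise in common bodies lie in one body.
\item Any two joints are inseparable in $H$.
\item If $k=5$, the $J_i$ are the two triangles and the three remaining edges of
a triangular prism. If $k>3$ and all $|J_i|=2$, then $k\ge9$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use $\sum_i(2|B_i|-3)=2|H|-3$ and $2$-connectivity.

(b) The claims about joints follow from (a). Deleting a vertex of degree $2$
leaves a body, which forces $k=3$. Three bodies meeting pairwise in three
distinct vertices also force $k=3$, by Lemma~\ref{l:tight}(b).

(c) If two vertices separate $H$, an edge count shows that one side, taken with
these two vertices, is tight. That side lies in a body, so its other vertices
are not joints.

(d) Let $k=5$. For each joint, choose a tree on the bodies containing it.
By (a) and (b), these trees form a simple triangle-free graph with five vertices
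and six edges, which must be $K_{2,3}$. There, every path of length two lies in
a $4$-cycle. If such a path came from one joint, the cycle would give three
bodies meeting pairwise in distinct joints. So all joints have $m_u=2$, and we
obtain the prism. Finally, if $k=7$ and all $|J_i|=2$, the $J_i$ form a
triangle-free graph with five vertices and seven edges, which is impossible.
\end{proof}

We call $H$ \emph{triangular} if $k=3$, a \emph{bar prime} if $k>3$ and all
$|J_i|=2$, and a \emph{plate prime} otherwise.

\begin{lemma}\label{l:parts}
\begin{enumerate}
\item A tight set $X\ne V$ overlaps some prime not contained in $X$.
\item Let $H$ be a prime which is maximal under inclusion. Then there are tight
sets $A_1,\dots,A_k$, partitioning the edges of $G$, such that $A_i\cap H=B_i$
and the sets $A_i\setminus H$ are disjoint. Every tight set either contains $H$
or lies in some $A_i$.
\end{enumerate}
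\end{lemma}

\begin{proof}
(a) Take a minimal tight set $K$ which overlaps $X$ and is not contained in it.
If $K$ is not prime, it is the union of overlapping proper tight subsets $B$ and
$B'$. An edge of $K\cap X$ lies in one of them, say $B$. Minimality gives
$B\subseteq X$, and then $B'\subseteq X$, a contradiction.

(b) Since $k\ge3$, two proper tight subsets of $H$ cannot cover its edges. So,
by Lemma~\ref{l:tight}(a), no two maximal tight sets not containing $H$
overlap. Let $A_i$ be the one containing $B_i$; then $A_i\cap H=B_i$. The union
$X$ of the $A_i$ is tight, and they partition its edges. Suppose that $X\ne V$.
The prime given by (a) does not contain $H$ and shares an edge with some $A_i$,
so it lies in $A_i$, which is absurd. Thus $X=V$. Counting edges now gives
$|V\setminus H|=\sum_i|A_i\setminus H|$.
\end{proof}

\subsection{The block structure}

Let $H$ be a prime. An \emph{assembly} is the restriction to $J$ of a
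realisation of $H$, up to direct congruence. Its \emph{input} is the list of its
restrictions to $J_1,\dots,J_k$, each up to direct congruence. A direct isometry
is determined by its effect on two points. So a realisation of $H$ amounts to
realisations of the bodies, together with an assembly having the corresponding
input.

The bodies have disjoint edge sets, so monodromy is transitive on
$\prod_i\Omega(B_i)$. Hence every element of this product gives an input with
the same number $d_H$ of assemblies. For triangular $H$ we have $d_H=2$.

Reflection fixes no assembly. It moves every input of a plate prime, and fixes
every input of the other primes. Take a set $\Delta_H$ of size $d_H$. Let
$\sigma_H$ be the identity on $\Delta_H$ for a plate prime, and a
fixed-point-free involution otherwise. A \emph{labelling} is a map from
assemblies to $\Delta_H$ which is bijective on the assemblies of each input and
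turns reflection into $\sigma_H$. Choose a labelling for every prime.

\begin{prop}\label{p:coord}
For every tight set $X$, the labels give a bijection
\[\Omega(X)\longrightarrow\prod_{H\subseteq X}\Delta_H,\]
where $H$ runs over primes. These bijections are compatible with restriction.
\end{prop}

\begin{proof}
This is clear for $|X|=2$. Otherwise $X$ contains a prime, by
Lemma~\ref{l:parts}(a). Apply Lemma~\ref{l:parts}(b) to a maximal prime $H$ of
$X$. A realisation of $X$ amounts to realisations of the $A_i$ and an assembly
of $H$ with the corresponding input. Every other prime lies in exactly one
$A_i$, so induction applies.
\end{proof}

Order the primes so that the \emph{ancestors} of $H$ are the primes properly
contained in it. For each set of primes closed under taking ancestors, partition
$\Omega(G)$ according to the restrictions to these primes. These partitions are
$\Gamma(G)$-invariant. By Proposition~\ref{p:coord} they are uniform, they
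commute, and they form a distributive lattice. In the language of~\cite{abc},
they are a poset block structure.

Put $\Delta^H=\prod_{K\subsetneq H}\Delta_K$. The \emph{generalised wreath
product}~\cite{bprs} of groups $W_H\le\Sym(\Delta_H)$ consists of all families
$g=(g_H)$ of functions $g_H:\Delta^H\to W_H$. It acts on $\prod_H\Delta_H$ by
\[(\delta g)_H=\delta_H\,g_H(\delta),\]
where $g_H(\delta)$ is evaluated on the ancestral coordinates of $\delta$.

For a bar prime, we take $W_H$ to be the group of even permutations commuting
with $\sigma_H$. This is the Weyl group $W(D_c)$ with $c=d_H/2$. For the other
primes we take $W_H=\Sym(\Delta_H)$.

\subsection{Flips}

In any graph, let $U$ be a component of the graph left by deleting two vertices
$a$ and $b$. The \emph{flip} of $U$ reflects the points of $U$ in the line
through $p_a$ and $p_b$, and so preserves edge lengths. We allow $U$ to be the
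only component.

Consider a flip in a prime $H$, and a prime $K\subseteq H$. By
Lemma~\ref{l:prime}(c), the flip reflects the assembly of $K$ if $K$ has a joint
in $U$, and fixes it otherwise. In coordinates, it applies $\sigma_K$ for just
those $K$ which have a joint in $U$. Let $\Sigma_H$ be the group generated by
the resulting permutations of $\Delta^H$. It is an elementary abelian
$2$-group which can be read off from the graph.

\section{History in Geometric Constraint Solving}\label{s:hist}

\subsection{Solvability by radicals}

The problem comes from computer-aided design, where a drawing has to be
recovered from its dimensions. Owen's algorithm~\cite{owen} splits the graph at
pairs of vertices and solves triangles. Owen and Power~\cite{op} proved that
$3$-connected planar Laman graphs are not solvable by radicals, by a reduction
to the prism. Jackson and Owen~\cite{jo-rad} characterised the planar graphs
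which are solvable by radicals. In~\cite{jo-eq} they showed that a planar Laman
graph has at least $2^{n-3}$ non-congruent realisations, and conjectured this
bound on the complex realisations of every Laman graph.

The groups in~\cite{msw} are $2$-groups, since all primes of the graphs treated
there are triangular. We know of no earlier solution of the non-planar problems,
but this account of the rigidity literature is from memory and may omit recent
work.

\subsection{Sources of the methods}

Primes are close to the Baranov trusses of kinematics, and decomposition into
maximal rigid subgraphs is studied in~\cite{bsww}. The translation of pairs of
points into lines in space goes back to Blaschke and Gr\"unwald. It was revived
by Elekes and Sharir~\cite{es} and applied to Laman graphs by Raz~\cite{raz}.
Hollering, Mazzucchelli, Parisi and Sturmfels~\cite{hmps} study the dimensions
and components of the resulting varieties, and we claim no novelty for the
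dimension formula in Proposition~\ref{p:lines}. For generic realisations,
Proposition~\ref{p:linked} is known from~\cite{jjs,jo-eq}.

Averaging two equivalent configurations is a classical device. The critical
locus is the pure condition of White and Whiteley~\cite{ww}, and valuations of
isotropic coordinates are used in~\cite{capco}. Computing a Galois group from
transitivity on pairs and one transposition is the method of
Harris~\cite{harris}; see also~\cite{esterov,sy}.

\section{Galois Groups}\label{s:galois}

We first study pairs of realisations, then bound the numbers $d_H$, and then
construct an element of the group which acts at a single input.

\subsection{Pairs of realisations}

Let $p=(x,y)$ and $q=(x',y')$ be configurations, in isotropic coordinates. Put
\[P_v=\begin{pmatrix}x_v&x'_v\\y'_v&y_v\end{pmatrix}.\]
The graph of the linear map $P_v$ is a line in $\mathbb P^3$. The lines of $u$
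and $v$ meet if and only if $\det(P_u-P_v)=0$, that is, if and only if $p$ and
$q$ give the same distance between $u$ and $v$.

The lines of a set $X$ are concurrent if and only if the differences $P_u-P_v$,
for $u,v\in X$, have a common non-zero kernel vector. This holds if $p|X$ and
$q|X$ are directly congruent, and for generic $p$ and $q$ it holds only then.

If $p=m+w$ and $q=m-w$, then $\det(P_u-P_v)=4\langle m_u-m_v,w_u-w_v\rangle$.
So $p$ and $q$ are equivalent exactly when $w$ is a motion at $m$. If $w$ is
trivial on $X$, then the lines of $X$ are concurrent.

For any graph $G$, let $Y(G)$ be the variety of families of \emph{distinct}
lines, indexed by $V$, in which adjacent lines meet. The \emph{type} of an
irreducible component records which pairs meet, and which triples are
concurrent, at its generic point.

\begin{prop}\label{p:lines}
Let $G$ be sparse. Every component of $Y(G)$ has dimension $4n-|E|$ and is
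determined by its type. Two vertices which meet on a component lie in a common
tight set.
\end{prop}

\begin{proof}
Each edge imposes one equation, so a component $Z$ has dimension at least
$4n-|E|$. We use induction on $n$. Choose $v$ of degree $j\le3$, and let $Z'$ be
the closure of the image of $Z$ in $Y(G-v)$. At a generic point of $Z'$, let
$\cT$ be the set of lines meeting the lines of all neighbours of $v$.

If the neighbours are pairwise skew, $\cT$ is irreducible of dimension $4-j$.
If two neighbours $r,s$ meet, then $\cT=\cT_1\cup\cT_2$, where $\cT_1$ consists
of the members through their common point and $\cT_2$ of those in their common
plane. Each $\cT_i$ is irreducible of dimension at most $2$. Its dimension is
$4-j$, unless $j=3$ and the neighbours meet pairwise. Call this last case
exceptional.

Outside the exceptional case,
\[\dim Z\le\dim Y(G-v)+4-j\le4n-|E|.\]
In the exceptional case $Z'\subseteq Y(G-v+ab)$, with $a,b$ fixed in advance by
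Lemma~\ref{l:tight}(c), and so
\[\dim Z\le4(n-1)-(|E|-2)+2=4n-|E|.\]
Thus equality holds, and $Z'$ is a component of $Y(G-v)$ or $Y(G-v+ab)$
respectively.

The type of $Z$ tells us which case occurs, and by induction it determines $Z'$.
Over a dense open subset of $Z'$, the sets $\cT$ in the skew case, and the sets
$\cT_1$ and $\cT_2$ otherwise, form irreducible families. The component $Z$ is
the closure of one of these. We may take $\cT_1$ if $r,s,v$ are concurrent on
$Z$, and must take $\cT_2$ otherwise. So the type determines $Z$.

Finally, if two vertices lie in no common tight set, then joining them keeps the
graph sparse. The locus where they meet therefore has smaller dimension.
\end{proof}

Hence $\dim Y(G)\le2n+3$ for rigid $G$. A pair of equivalent generic
configurations, moved by independent generic direct isometries, has
transcendence degree $2n+3$. So it is a generic point of a component. For Laman
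$G$, two pairs of realisations on the same component lie in the same
$\Gamma(G)$-orbit.

\begin{prop}\label{p:linked}
Let $C$ be an $M$-connected graph on $n$ vertices.
\begin{enumerate}
\item Inseparable vertices meet on every component $Z$ of $Y(C)$ of dimension
$2n+3$.
\item Equivalent generic configurations of $C$ differ by flips and a direct
isometry.
\end{enumerate}
\end{prop}

\begin{proof}
Let $C$ be $3$-connected. We show that all pairs meet on $Z$, which gives both
claims. Use Theorem~\ref{t:jj}(b). The case of $K_4$ and the addition of an edge
are immediate. Suppose that $C$ is a $1$-extension of $C'$ with new vertex $v$.
Since $C-v$ is rigid, the projection $Z'$ has dimension at most $2n+1$. The
fibres must then have dimension $2$, so the neighbours of $v$ meet pairwise, and
$Z'$ is a component of $Y(C')$ of dimension $2n+1$.

By induction its lines meet pairwise, so they are all concurrent or all
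coplanar. By dimension they are generic subject to this. A line meeting three
generic concurrent lines passes through their common point, and dually for
coplanar lines. So the line of $v$ meets all the others.

Otherwise, take $V_1,V_2,a,b$ as in Theorem~\ref{t:jj}(c), and put
$C_i=C[V_i]+ab$. The closures $Z_i$ of the projections of $Z$ have dimension at
most $2|V_i|+3$, because $C_i-ab$ is rigid. Like $Z$, they are invariant under
$\mathrm{PGL}_4(\C)$. The orbit $O$ of the pair of lines at $a,b$ has dimension
$8$ if they are skew and $7$ if they meet. Thus
\[2n+3\le\dim Z_1+\dim Z_2-\dim O\le2n+10-\dim O.\]
So $a$ and $b$ meet, and $Z_i$ is a component of $Y(C_i)$ of dimension
$2|V_i|+3$. Two inseparable vertices lie in one $V_i$ and are inseparable in
$C_i$. This proves (a) by induction.

For (b), the two configurations are now equivalent on each $C_i$. A flip of $U$
in $C_1$ extends to a product of flips in $C$: we reflect $V_2$ as well if $U$
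contains $a$ or $b$. The same holds with the sides exchanged. By induction we
can make the configurations congruent on both sides, and flips at $a,b$ finish
the proof.
\end{proof}

\begin{cor}\label{c:principal}
Let $H$ be a prime.
\begin{enumerate}
\item If two vertices in no common body meet on a component of $Y(H)$, then all
pairs of joints meet on it.
\item If $k\ge5$, there is at most one component of $Y(H)$ on which each body is
concurrent but the joints do not meet pairwise.
\end{enumerate}
\end{cor}

\begin{proof}
For such vertices $u,v$ we have $[u,v]=H$. So (a) follows from
Lemma~\ref{l:prime}(c) and Proposition~\ref{p:linked}, applied to $H+uv$. On a
component as in (b), the meeting pairs and the concurrent triples are exactly
those inside bodies, by (a) and Lemma~\ref{l:prime}(b). This fixes its type.
\end{proof}

We call the component in (b) \emph{principal}.

\subsection{Counting assemblies}

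\begin{lemma}\label{l:null}
Let $G$ be sparse, and let $Q$ be a non-degenerate quadratic form on $\C^3$. The
injective maps $R:V\to\C^3$ with $Q(R_e)=0$ for all edges form a variety of
dimension at most $3n-|E|$.
\end{lemma}

\begin{proof}
A null cone has dimension $2$, and two cones with distinct vertices meet in
dimension at most $1$. Suppose that the cones at distinct points $0,b,c$ have
infinitely many common points $r$. These satisfy
\[Q(r)=0,\qquad2\langle r,b\rangle=Q(b),\qquad2\langle r,c\rangle=Q(c).\]
If $b,c$ were independent, the last two equations would define a line on the
cone $Q=0$. That line passes through $0$, so $b$ and $c$ would be null vectors
orthogonal to its null direction. Both would then be parallel to it, a
contradiction. So $c=tb$ with $t\ne0,1$, which forces $Q(b)=0$. Thus all three
differences between $0,b,c$ are null.

Now induct as in Proposition~\ref{p:lines}. Deleting a vertex $v$ of degree
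$j\le3$ gives fibres of dimension at most $3-j$, except that for $j=3$ they may
have dimension $1$ over the variety of $G-v+ab$. That part has dimension at most
$3(n-1)-(|E|-2)+1=3n-|E|$.
\end{proof}

\begin{theorem}\label{t:count}
A Laman graph on $n$ vertices has $|\Omega(G)|\ge2^{n-2}$. A prime with $k$
bodies has $d_H\ge2^{(k-1)/2}$.
\end{theorem}

\begin{proof}
Use Cartesian coordinates, and let $p^0=(s,0)$ be a generic collinear
configuration. Fix an edge $ab$. The points of $\cX(G)$ near $p^0$ are
$(s+\xi,z)$ with $\xi_a=z_a=z_b=0$, and
\[\lambda_e-\lambda_e(p^0)=(2s_e\xi_e+z_e^2)+\xi_e^2.\]
Give the $n-1$ variables $\xi_v$ weight $2$, and the $n-2$ variables $z_v$
weight $1$. We claim that the bracketed expressions, which have weight $2$,
vanish together only at the origin.

Any other common zero has $z\ne0$, so $z$, $s$ and the constant function are
linearly independent. Put $r=-2\xi$, so that $z_e^2=s_er_e$. Then
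\[\bigl(s,\ \alpha z+\beta s+\gamma,\
\alpha^2r+2\alpha\beta z+\beta^2s+\epsilon\bigr)\]
is a four-dimensional family of maps as in Lemma~\ref{l:null}, for the form
$z^2-sr$. Since $s\in\C^V$ is generic, the variety of such maps has dimension at
least $n+4$. The lemma bounds it by $n+3$, and the claim follows.

By the weighted B\'ezout formula~\cite[\S12]{agv}, $\lambda$ is finite at $p^0$,
of local degree $2^{2n-3}/2^{n-1}$. So nearby generic lengths have exactly
$2^{n-2}$ realisations near $p^0$.

Apply this to a prime $H$ and to its bodies. The $2^{|H|-2}$ realisations near
$p^0$ give at most $\prod_i2^{|B_i|-2}$ lists of restrictions to the bodies.
Since $|H|-2-\sum_i(|B_i|-2)=(k-1)/2$, some list occurs at least $2^{(k-1)/2}$
times.
\end{proof}

\begin{cor}\label{c:degree}
A plate prime has $d_H\ge6$, and a bar prime has $d_H\ge16$. For these primes
$W_H$ is not solvable. Moreover the principal component exists and contains
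pairs of generic realisations, and $\Gamma(G)$ is transitive on ordered pairs of
non-congruent assemblies with a common input.
\end{cor}

\begin{proof}
The prism has $24$ realisations up to direct isometries~\cite{bs,capco}, hence
six for each choice of orientations of its two triangles. The bounds now follow
from Lemma~\ref{l:prime}(d) and Theorem~\ref{t:count}. In particular, pairs of
assemblies as described exist. Gluing the same bodies onto both gives a pair of
realisations on the principal component. Finally, $\Gamma(G)$ induces the whole
of $\Gamma(H)$.
\end{proof}

\subsection{Folds}

Let $H$ be a prime on $h$ vertices. A \emph{fold} is an irreducible hypersurface
$S\subset\cX(H)$ whose generic point is critical, but is non-critical on every
body. Its inverse image among all configurations has dimension $2h-1$. Its
generic point is injective and has no four collinear points, since either
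failure has codimension at least two.

We shall use the following observation twice.
\begin{itemize}
\item[$(*)$] Suppose that the line of $v$ meets those of $a,b,c$, and that
$\sum_{u=a,b,c}\omega_u(P_u-P_v)=0$ with all $\omega_u\ne0$. Then the lines of
$a,b,c$ meet pairwise.
\end{itemize}
Indeed, three null vectors of the quadratic form $\det$ with sum zero are
pairwise orthogonal.

\begin{lemma}\label{l:fold}
Every prime has a fold. Let $m$ be a generic point of any fold $S$.
\begin{enumerate}
\item The stress at $m$ is unique up to scale, and is non-zero on every edge.
\item Any $2h-4$ of the edge lengths of $m$ are algebraically independent.
\item In suitable local coordinates at $m$, the map $\lambda$ is
$(t_1,t_2,\dots)\mapsto(t_1^2,t_2,\dots)$.
\item If $k\ge5$ and $v$ is a joint of degree $3$, then $m|(H-v)$ is generic.
\end{enumerate}
\end{lemma}

\begin{proof}
As $d_H\ge2$, there are distinct realisations $p,q$ with directly congruent
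bodies. After rotating $q$ generically, the average $(p+q)/2$ is similar to $p$
on every body, and so is non-critical there. The motion $(p-q)/2$ is
non-trivial, since otherwise $p$ and $q$ would be directly congruent. So the
average is critical. The critical locus is the zero set of a Jacobian, and any
component through this point is a fold.

\medskip

(a) Suppose that $H-f$ has a non-zero stress at $m$, for some edge $f$. Then its
motions at $m$ form a space of dimension at least $5$. As $m$ varies in $S$, the
pairs $(m+w,m-w)$ sweep out a variety of dimension at least $2h+4$, which is
therefore a component of $Y(H-f)$. Letting $m$ range over generic configurations
instead, we obtain a different component.

Every tight set of $H-f$ lies in a body. So in both cases $w$ is trivial on it,
and its lines are concurrent. By Proposition~\ref{p:lines} and
Lemma~\ref{l:tight}(b), no other pairs meet and no other triples are concurrent.
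The two components have the same type, a contradiction. Thus no non-zero stress
vanishes on an edge, and uniqueness follows.

\medskip

(b) Suppose that $\lambda|S$ has fibres of positive dimension. The pairs of
equivalent points $p,q$ of $S$ near $m$, with their isometries, then form a
family of dimension at least $2h+3$. It yields a component $Z$ of $Y(H)$ on
which $p\in S$. The bodies are non-critical, so they are directly congruent in
$p$ and $q$.

If the joints met pairwise on $Z$, there would be at most two choices of
$q\in\cX(H)$ for each $p$, giving dimension only $2h+2$. So they do not. Hence
$k\ge5$ and $Z$ is principal. But on the principal component $p$ is generic,
a contradiction.

Thus $\lambda(m)$ is a generic point of a hypersurface. Its normal vector is the
stress, which has no zero coordinate. So forgetting any one coordinate projects
the hypersurface dominantly.

\medskip

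(c) By (b), the local form at a generic point of $S$ is
$(t_1^j,t_2,\dots)$ for some $j\ge2$. The set of equivalent pairs therefore has
$j$ branches at $(m,m)$. Write nearby pairs as $(m'+w,m'-w)$. Then either $w$ is
a trivial motion, or $m'\in S$ and $w$ is any motion at $m'$. These two sets are
manifolds, so $j=2$.

\medskip

(d) Otherwise $S$ is invariant under moving $v$. Choose the stress $\omega$ to
vary holomorphically on $S$. Differentiate the identity
$\sum_e\omega_e\langle m_e,w_e\rangle=0$, valid for every fixed $w$, with
respect to $m_v$. When $w$ is a motion at $m$, this gives
$\sum_u\omega_{uv}(w_u-w_v)=0$.

The pairs $(m+w,m-w)$ sweep out a component $Z$ of $Y(H)$, of dimension
$(2h-1)+4$. By $(*)$, the neighbours of $v$ meet pairwise on $Z$. Two of them
are joined to $v$ in different bodies, and these lie in no common body by
Lemma~\ref{l:prime}(b). So the joints meet pairwise on $Z$, by
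Corollary~\ref{c:principal}. Since $m|J$ is not collinear, every motion is
trivial on $J$, and hence on $H$. This contradicts criticality.
\end{proof}

The next lemma says that different inputs branch over different hypersurfaces.

\begin{lemma}\label{l:unique}
Let $p$ be a generic point of a fold of $H$, and let $q$ be critical and
equivalent to $p$. Then $p|J$ and $q|J$ are congruent.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:fold}(b), each body is generic in both $p$ and $q$, and their
common length vector is a generic point of a hypersurface $D$. At both points
the image of $d\lambda$ contains the tangent space of $D$, and so equals it.
Thus $p$ and $q$ have a common stress $\omega$ with no zero coordinate.

Suppose that $k=3$, and let $B$ be a body with joints $a,b$. Put
$F=\sum\omega_{au}(P_a-P_u)$, summed over the edges of $B$ at $a$. Equilibrium
at the vertices of $B\setminus\{a,b\}$ gives
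\[\sum_{e\subseteq B}\omega_e\,P_e\otimes P_e=F\otimes(P_a-P_b).\]
The left side is symmetric, so $F=\kappa(P_a-P_b)$. Here $\kappa\ne0$, as $p|B$
has no non-zero stress. Applying the bilinear form of $\det$ gives
$\det(P_a-P_b)=0$. So the three distances between joints agree.

Now let $k\ge5$, and use induction on $h$. Take a vertex $v$ of degree $3$, with
neighbours $a,b,c$. By $(*)$, all distances on $\{v,a,b,c\}$ agree in $p$ and
$q$.

\medskip

\emph{Case 1: $v$ is a joint.} Then $p|(H-v)$ is generic, by
Lemma~\ref{l:fold}(d). Let $\phi$ be the isometry carrying $p$ to $q$ on
$\{v,a,b,c\}$. Replace $p_v$ by a point $z$ which is generic over all the data,
and replace $q_v$ by $\phi(z)$. This gives equivalent generic configurations of
$H$ in which the neighbours of $v$ meet pairwise. Two of these neighbours lie in
no common body, so by Corollary~\ref{c:principal} the new configurations are
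related on $J$ by an isometry $\psi$. As $|J|\ge4$, $\psi$ is determined on
$J\setminus\{v\}$, independently of $z$. Since $\psi(z)=\phi(z)$, we have
$\psi=\phi$. Hence $\phi$ carries $p|J$ to $q|J$.

\medskip

\emph{Case 2: $v$ lies in only one body, say $B_1$.} By Lemma~\ref{l:tight}(c)
we may suppose that $H'=H-v+ab$ is Laman. Its edges are partitioned by the tight
sets $B_1-v,B_2,\dots,B_k$. Let $K$ be a minimal tight set of $H'$ contained in
none of these. Then $K$ is a prime, whose bodies are its intersections with the
sets that it overlaps.

The union of those sets is tight and has no further edges. Restoring $v$ if
$B_1-v$ is among them gives a tight set of $H$ made of two or more bodies, which
must be $H$. So $K$ has $k$ bodies. Comparing the first formula of
Lemma~\ref{l:prime}(a) for $K$ and $H$ shows that $K$ contains all of $J$. Its
bodies therefore have the same joint sets $J_i$.

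When the bodies are non-critical, a motion is a list of trivial motions of the
bodies which agree at the joints. So criticality depends only on the
configuration of the joints, and both $p|K$ and $q|K$ are critical. They are
equivalent, since the distance $ab$ agrees. Also $p|K$ has transcendence degree
at least $2|K|-1$, so it is a generic point of a fold of $K$. Induction
completes the proof.
\end{proof}

We must also control realisations which escape to infinity. Along an algebraic
arc of length vectors, realisations are given by Puiseux series $(x(t),y(t))$ in
isotropic coordinates. Let $\nu$ denote the order in $t$.

\begin{lemma}\label{l:infinity}
Let $G$ be Laman, with $n\ge3$.
\begin{enumerate}
\item If any $2n-4$ coordinates of $\lambda^0\in\C^E$ are algebraically
independent, then along an arc tending to $\lambda^0$ every realisation
converges in $\cX(G)$.
\item If $n\ge4$, then $\Gamma(G)$ consists of even permutations.
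\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\nu(y_e)=-\nu(x_e)$. If this is independent of $e$, a direct
isometry makes the realisation converge. Otherwise partition $E$ into
$E_1,\dots,E_l$, with $l\ge2$, by increasing value of $\nu(x_e)$.

Extend a maximal forest in $E_{j+1}\cup\dots\cup E_l$ to one in
$E_j\cup\dots\cup E_l$, using $r_j$ edges. For $e\in E_j$, the leading
coefficient of $x_e$ is a signed sum of the leading coefficients on these $r_j$
edges. Also $\sum r_j=n-1$. The reverse order gives numbers $s_j$ for $y$ in the
same way.

The products $x_ey_e$ are unchanged by scaling $x$ and $y$ inversely. So
$\lambda^0|E_j$ has transcendence degree at most $r_j+s_j-1$. By hypothesis this
degree is $|E_j|$. Summing gives $2n-3\le2n-2-l$, a contradiction.

\medskip

(b) Since $\C^E$ is simply connected, $\Gamma(G)$ is generated by conjugates of
the monodromies around generic points $\lambda^0$ of hypersurfaces. Such a
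monodromy multiplies a root of $t$ by a root of unity, so it preserves orders
and constant terms.

Suppose that one of its cycles contains both $(x,y)$ and its mirror image. Then
$\nu(x_e)-\nu(y_e)$ is independent of $e$, and we may rotate to make it zero.
Now all orders are non-negative, and the constant terms satisfy
$x_e(0)=\rho\,y_e(0)$ for a constant $\rho$. So
$\lambda^0_e=(\sqrt\rho\,y_e(0))^2$, and $\lambda^0$ has transcendence degree at
most $n-1<2n-4$. This is false. Hence reflection pairs off the cycles, and the
permutation is even.
\end{proof}

Let $N_H$ be the normal subgroup of $\Gamma(G)$ which acts trivially on
$\Omega(X)$ for every tight set $X$ not containing $H$. It fixes all inputs
of $H$.

\begin{prop}\label{p:local}
If $H$ is triangular, then for every assembly $\alpha$ some element of $N_H$
acts on the set of all assemblies of $H$ as $(\alpha\ \bar\alpha)$. Otherwise,
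for any two non-congruent assemblies $\alpha,\beta$ with a common input, some
element acts as $(\alpha\ \beta)(\bar\alpha\ \bar\beta)$.
\end{prop}

\begin{proof}
By normality, together with transitivity on assemblies and
Corollary~\ref{c:degree}, it is enough to find one such element. Let $p$ be a
generic point of a fold of $H$. Extend its lengths by independent
transcendentals to $\lambda^0\in\C^E$, a generic point of a hypersurface. Let
$\tau$ be the monodromy of a small loop around this hypersurface at $\lambda^0$.
A tight set not containing $H$ misses an edge of $H$, so its lengths at
$\lambda^0$ are generic. Hence $\tau\in N_H$.

As the loop shrinks, each realisation of $H$ tends to a point $q$ equivalent to
$p$, by Lemma~\ref{l:infinity}(a). If $q$ is not critical, $\tau$ fixes that
realisation. By Lemma~\ref{l:fold}(c), exactly two realisations $p^+,p^-$ tend
to $p$, and $\tau$ exchanges them. They have the same bodies, so their
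assemblies $\alpha,\beta$ are distinct and have a common input.

Let $\gamma$ be any assembly moved by $\tau$. It comes from a realisation with a
critical limit $q$. By Lemma~\ref{l:unique}, after reflecting if necessary,
$q|J$ is directly congruent to $p|J$. Each body has generic lengths at
$\lambda^0$, so the direct congruence of $q|J_i$ and $p|J_i$ persists nearby.
Thus $\gamma$ has the same input as $\alpha$. Gluing the bodies of $p^+$ onto
$\gamma$ gives a realisation tending to $p$, so $\gamma\in\{\alpha,\beta\}$.

Therefore $\tau$ moves only $\alpha$, $\beta$ and their mirror images. If $k=3$,
then $\beta=\bar\alpha$. If $k\ge5$, then $p|J$ is not collinear and so is not
directly congruent to its mirror image. In that case $\beta\ne\bar\alpha$.
\end{proof}

\subsection{The embedding and its image}

Each element of $\Delta^H$ specifies realisations of the bodies of $H$, and so
an input.

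\begin{lemma}\label{l:input}
Two elements of $\Delta^H$ give equal or mirror-image inputs if and only if they
lie in the same $\Sigma_H$-orbit.
\end{lemma}

\begin{proof}
A flip fixes or reflects the assembly of $H$, which gives one direction.
Reflection is a product of flips, so for the converse we may suppose that the
inputs are equal. Gluing both lists of bodies onto one assembly gives
realisations $p,q$ of $H$ with $p|J=q|J$.

Add a new vertex $z$, with $p_z=q_z$ generic, and let $C$ be the union of $H$
and the complete graph on $J\cup\{z\}$. Choose three joints $a,b,c$ in no common
body. By Lemma~\ref{l:tight}(b), the sets $[a,b]$, $[b,c]$ and $[a,c]$ cover the
edges of $H$. So every edge of $C$ lies in the complete graph, or shares a
circuit with one of its edges. Hence $C$ is $M$-connected. By
Proposition~\ref{p:linked}(b), $p$ and $q$ differ by flips of $C$. Up to direct
isometry, each of these restricts to a product of flips of $H$.
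\end{proof}

We can now describe the Galois group.

\begin{theorem}\label{t:main}
Let $G$ be a Laman graph. For suitable labellings, $\Gamma(G)$ consists of
exactly those elements $(g_H)$ of the generalised wreath product of the groups
$W_H$ for which each $g_H$ is constant on $\Sigma_H$-orbits. In particular,
\[|\Gamma(G)|=\prod_H|W_H|^{\,|\Delta^H/\Sigma_H|}.\]
\end{theorem}

\begin{proof}
For triangular and plate primes, take any labellings. For a bar prime, label the
assemblies of one input $y_0$, and transport the labels to each other input by
some element of $\Gamma(G)$.

An element $g\in\Gamma(G)$ maps the assemblies of an input $y$ to those of $yg$,
and so induces a permutation $g_H(y)$ of $\Delta_H$. Since $g$ commutes with
reflection, $g_H(y)$ commutes with $\sigma_H$, and $g_H(\bar y)=g_H(y)$. By
Lemma~\ref{l:input}, $g_H$ is a function on $\Delta^H$ which is constant on
$\Sigma_H$-orbits.

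For a bar prime we must check that $g_H(y)$ is even. Let $T$ be the graph on $J$
with edges $J_i$. The lengths in $y_0$ are transcendental and depend on disjoint
sets of variables, so they are algebraically independent. By
Lemma~\ref{l:prime}(a), $T$ is Laman. The assemblies of $y_0$ form $\Omega(T)$,
and the stabiliser of $y_0$ acts on them as a subgroup of $\Gamma(T)$. By the
choice of labels, $g_H(y)$ is induced by this stabiliser. It is even by
Lemma~\ref{l:infinity}(b). This proves one inclusion.

For the other, note that the permutations in Proposition~\ref{p:local} generate
a copy of $W_H$ for each set $\{y,\bar y\}$ of inputs, acting trivially at all
other inputs. By Lemma~\ref{l:input}, every $\Sigma_H$-invariant function
$\Delta^H\to W_H$ is therefore the $H$-component of an element of $N_H$.

List the primes as $H_1,\dots,H_r$ in order of size, and let $g$ satisfy the
stated conditions. Suppose that $f\in\Gamma(G)$ agrees with $g$ at
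$H_1,\dots,H_{j-1}$. Choose $u\in N_{H_j}$ whose $H_j$-component is the
pointwise product $g_{H_j}f_{H_j}^{-1}$. No earlier prime contains $H_j$, so $u$
fixes all earlier coordinates. Hence $uf$ agrees with $g$ at $H_1,\dots,H_j$.
By induction, $g\in\Gamma(G)$.
\end{proof}

\subsection{Solvability by radicals}

Now let $G=(V,E)$ be any graph, let $p$ be a generic configuration, and put
$L=\Q(\lambda_e(p):e\in E)$. The graph is \emph{radically solvable} if some
configuration congruent to $p$ has its coordinates in a radical extension of
$L$. It is \emph{quadratically solvable} if a tower of quadratic extensions
suffices. Either property forces $G$ to be rigid, by transcendence degree.

Let $G$ be rigid, and fix a spanning Laman subgraph $G_0$. Tight sets and primes
will refer to $G_0$. A prime is \emph{braced} if it is contained in $[u,v]$ for
some edge $uv$ of $G$ outside $G_0$.

\begin{theorem}\label{t:rad}
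For a rigid graph $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is radically solvable;
\item $G$ is quadratically solvable;
\item every prime of $G_0$ is triangular or braced.
\end{enumerate}
\end{theorem}

\begin{proof}
By the \emph{invariants} of a generic configuration we mean its distances and
signed areas. They determine it up to direct congruence. Let $L_0$ be generated
by the edge lengths of $G_0$, and $\widehat L$ by the invariants of all its
realisations. Then $L_0\subseteq L\subseteq\widehat L$, and
$\Gal(\widehat L/L_0)$ is a permutation group on $\Omega(G_0)$ containing the
monodromy group $\Gamma(G_0)$. Clearly (b) implies (a).

\medskip

(a) $\Rightarrow$ (c). Let $H$ be an unbraced prime. Then $N_H$ acts trivially
on $\Omega([u,v])$ for every $uv\in E$, so $N_H\le\Gal(\widehat L/L)$. On the
orbit of the assembly $p|J$ it induces $W_H$. The invariants of $p|J$ lie in a
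radical extension of $L$, so $W_H$ is solvable. By Corollary~\ref{c:degree},
$H$ is triangular.

\medskip

(c) $\Rightarrow$ (b). List the primes in order of size. Starting from $L$,
adjoin the invariants of $p|H$ for each prime $H$ in turn. Let $q$ be a
conjugate of $p$ over the field reached just before $H$. Then $q$ is equivalent
to $p$ on $G$. By Proposition~\ref{p:coord}, it has the same realisations of the
bodies of $H$.

If $H$ is triangular, this leaves two possibilities for $q|H$. If $H$ is braced
by $uv$, apply Proposition~\ref{p:linked}(a) to $[u,v]+uv$. It shows that $q|J$
is congruent to $p|J$, so again there are at most two possibilities. Thus each
step has degree at most $2$.

By Proposition~\ref{p:coord}, the last field contains all invariants of $p$.
One more square root gives coordinates with a chosen edge along an axis.
\end{proof}

\begin{cor}\label{c:conj}
A $3$-connected graph on at least four vertices is radically solvable if and
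only if it is redundantly rigid. In particular, no such Laman graph is radically
solvable.
\end{cor}

\begin{proof}
Suppose that $G$ is redundantly rigid. By Theorem~\ref{t:jj}(a) and
Proposition~\ref{p:linked}(a), every conjugate of $p$ over $L$ has the same
distances as $p$. So all distances lie in $L$, and $G$ is quadratically
solvable.

Conversely, suppose that $G$ is radically solvable but $G-e$ is not rigid. Then
$e$ belongs to $G_0$. It lies in no set $[u,v]$ with $uv$ an edge outside $G_0$,
since otherwise $G_0-e+uv$ would be Laman. By Lemma~\ref{l:parts}(a), some prime
contains $e$; choose a maximal one, $H$. It is unbraced, and so it is
triangular.

Take $A_1,A_2,A_3$ as in Lemma~\ref{l:parts}(b). For $uv\in E$, the set $[u,v]$
does not contain $H$, so it lies in one of them. Since $n\ge4$, some $A_i$ has a
vertex which is not a joint. Its two joints separate that vertex from the third
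joint, contradicting $3$-connectivity.
\end{proof}

\section{Miscellanea}\label{s:misc}

\subsection{Small examples}

Table~\ref{t:ex} gives four instances of Theorem~\ref{t:main}. We use the known
numbers of realisations of the prism and of $K_{3,3}$; see~\cite{bs,capco}.

The primes of the prism are its two triangles and the whole graph $H$. The group
$\Sigma_H$ reflects the two triangles simultaneously, so it has two orbits on
the four points of $\Delta^H$. Each orbit contributes a copy of $S_6$.

\begin{table}[htbp]
\[\begin{array}{|l|l|r|l|}
\hline
\hbox{Graph}&\hbox{Numbers }d_H&|\Omega|&\hbox{Galois group}\\
\hline
K_4\hbox{ minus an edge}&2,2&4&S_2^2\\
K_4\hbox{ with an edge subdivided}&2,2,2&8&S_2^2\rtimes S_2^2\\
\hbox{Prism}&2,2,6&24&S_6^2\rtimes S_2^2\\
K_{3,3}&16&16&W(D_8)\\
\hline
\end{array}\]
\caption{\label{t:ex}Galois groups of some small Laman graphs}
\end{table}

In general, $d_H=|\Omega(H)|/\prod_i|\Omega(B_i)|$ can be found by the
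combinatorial algorithm of~\cite{capco}. So $\Gamma(G)$ can be computed from the
graph without solving any equations.

\subsection{Some problems}

\qquad1. Over $\Q$, the factor of a bar prime could be twice as large as
$W(D_c)$, because of a quadratic extension of constants. Which quadratic fields
occur?

\medskip

2. Theorem~\ref{t:count} gives $2^{n-2}$ complex realisations near a collinear
configuration. Can the configuration and the lengths always be chosen so that
all of them are real?

\medskip

3. Do the realisations of a minimally rigid graph in three dimensions carry a
similar block structure? If so, which groups occur as its factors?

\begin{thebibliography}{99}

\bibitem{abc} M. Anagnostopoulou-Merkouri, R. A. Bailey and P. J. Cameron,
Permutation groups, partition lattices and block structures, arXiv preprint,
2024.

\bibitem{agv} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko,
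\emph{Singularities of Differentiable Maps}, Vol.~I, Birkh\"auser, 1985.

\bibitem{bprs} R. A. Bailey, C. E. Praeger, C. A. Rowley and T. P. Speed,
Generalized wreath products of permutation groups, \emph{Proc. London Math.
Soc.} \textbf{47} (1983).

\bibitem{bsww} T. Baker, M. Sitharam, M. Wang and J. Willoughby, Optimal
decomposition and recombination of isostatic geometric constraint systems for
designing layered materials, \emph{Comput. Aided Geom. Design} \textbf{40}
(2015).

\bibitem{bs} C. Borcea and I. Streinu, The number of embeddings of minimally
rigid graphs, \emph{Discrete Comput. Geom.} \textbf{31} (2004).

\bibitem{capco} J. Capco, M. Gallet, G. Grasegger, C. Koutschan, N. Lubbes and
J. Schicho, The number of realizations of a Laman graph, \emph{SIAM J. Appl.
Algebra Geom.} \textbf{2} (2018).

\bibitem{es} Gy. Elekes and M. Sharir, Incidences in three dimensions and
distinct distances in the plane, \emph{Combin. Probab. Comput.} \textbf{20}
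(2011).

\bibitem{esterov} A. Esterov, Galois theory for general systems of polynomial
equations, arXiv:1801.08260.

\bibitem{harris} J. Harris, Galois groups of enumerative problems, \emph{Duke
Math. J.} \textbf{46} (1979).

\bibitem{hmps} B. Hollering, E. Mazzucchelli, M. Parisi and B. Sturmfels,
Varieties of lines in 3-space, preprint, 2025.

\bibitem{jj} B. Jackson and T. Jord\'an, Connected rigidity matroids and unique
realizations of graphs, \emph{J. Combin. Theory Ser. B} \textbf{94} (2005).

\bibitem{jjs} B. Jackson, T. Jord\'an and Z. Szabadka, Globally linked pairs of
vertices in equivalent realizations of graphs, \emph{Discrete Comput. Geom.}
\textbf{35} (2006).

\bibitem{jo-eq} B. Jackson and J. C. Owen, Equivalent realisations of a rigid
graph, \emph{Discrete Appl. Math.} \textbf{256} (2019).

\bibitem{jo-rad} B. Jackson and J. C. Owen, Radically solvable graphs,
\emph{J. Combin. Theory Ser. B} \textbf{136} (2019).

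\bibitem{laman} G. Laman, On graphs and rigidity of plane skeletal structures,
\emph{J. Engrg. Math.} \textbf{4} (1970).

\bibitem{msw} M. Makhul, J. Schicho and A. Warren, On Galois groups of type-1
minimally rigid graphs, arXiv preprint, 2023.

\bibitem{owen} J. C. Owen, Algebraic solution for geometry from dimensional
constraints, \emph{Proc. ACM Symposium on Solid Modeling Foundations and CAD/CAM
Applications}, 1991.

\bibitem{op} J. C. Owen and S. C. Power, The non-solvability by radicals of
generic 3-connected planar Laman graphs, \emph{Trans. Amer. Math. Soc.}
\textbf{359} (2007).

\bibitem{raz} O. E. Raz, Configurations of lines in space and combinatorial
rigidity, \emph{Discrete Comput. Geom.} \textbf{58} (2017).

\bibitem{sy} F. Sottile and T. Yahl, Galois groups in enumerative geometry and
applications, arXiv:2108.07905.

\bibitem{ww} N. White and W. Whiteley, The algebraic geometry of stresses in
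frameworks, \emph{SIAM J. Algebraic Discrete Methods} \textbf{4} (1983).

\end{thebibliography}

\end{document}
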